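\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\go}{\rightsquigarrow}

\begin{document}

\title{Stein surfaces admit Lefschetz fibrations of genus three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact Stein surface is deformation equivalent to the total space of a positive allowable Lefschetz fibration over the disk whose fiber has genus three. More precisely, any positive allowable Lefschetz fibration can be brought to genus three by Hurwitz moves, stabilizations and destabilizations. As an application, every regular Lagrangian disk or sphere in a Weinstein $4$-manifold is a thimble or a matching cycle of a genus three fibration.
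\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Section~\ref{subsec:background} describes the problem and earlier work on it. The answer and an outline of its proof are in Section~\ref{subsec:main}, and some consequences are in Section~\ref{subsec:applications}.

\subsection{Background}\label{subsec:background}

Loi and Piergallini \cite{LP} and Akbulut and \"Ozba\u{g}c\i{} \cite{AO} showed that every compact Stein surface $W$ fibers over the disk with Lefschetz singularities. The fiber is a compact surface with boundary, and the fibration is \emph{positive} and \emph{allowable}: its monodromy is factored into right-handed Dehn twists along homologically nontrivial curves. The fibration recovers the Stein structure, or equivalently the Weinstein structure \cite{CE}, up to deformation; see \cite{Pl,GP}.

The constructions in these papers read a fiber off a handle diagram, and its genus grows with the size of the diagram. Some growth in the topology of the fiber is unavoidable, since its fundamental group surjects onto $\pi_1(W)$. That growth might, however, be absorbed by boundary components.

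\begin{question}\label{q:main}
Is there a number $g_0$ such that every compact Stein surface admits a positive allowable Lefschetz fibration with fiber of genus at most $g_0$?
\end{question}

Etnyre's restrictions on fillings of planar contact manifolds \cite{Et} rule out $g_0=0$. The published upper bounds that we know of concern particular families. Most recently, Tanaka constructed genus one fibrations on traces of positive twist knots and of the torus knots $T_{2,2k+1}$ \cite{Ta1}, and fibrations on traces of alternating knots whose genus is a count of regions in a diagram \cite{Ta2}. For closed symplectic $4$-manifolds the corresponding question has a negative answer, because a Lefschetz pencil of genus $g$ forces $b_1\leq 2g$.

Question~\ref{q:main} is the four-dimensional form of the problem of bounding the \emph{support genus} of Etnyre and \"Ozba\u{g}c\i{} \cite{EO}, the least genus of an open book supporting a contact $3$-manifold. The closest earlier work lies on that side. Orbegozo Rodriguez and Stenhede \cite{OS} proved that the support genus of a connected sum is at most the larger of the support genera of the summands, and the preprint \cite{Seif} gives genus one open books for Boothby--Wang structures over surfaces of any positive genus. Results about open books do not answer Question~\ref{q:main}. The monodromy of an open book on $\partial W$ need not have a positive factorization \cite{Wa,BEV}. When it has one, the resulting filling need not be $W$, and a single genus one open book can bound infinitely many different Stein surfaces \cite{BV}.

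\subsection{Main results}\label{subsec:main}

We answer Question~\ref{q:main} with $g_0=3$. All Weinstein domains in this paper are connected.

\begin{theorem}\label{thm:main}
Every $4$-dimensional Weinstein domain is deformation equivalent to the total space of a positive allowable Lefschetz fibration over $\D^2$ whose fiber has genus three.
\end{theorem}

The genus three fibration is obtained from any given one by Hurwitz moves, stabilizations and destabilizations; see Theorem~\ref{thm:main_alt}.

Our basic move resembles a device of Breen, Roy and Wang \cite{BRW}, which builds on work of Johns \cite{Jo} and Lee \cite{Le}. To make a regular Lagrangian project to an arc, they construct a fibration step by step along that arc, keeping the unfinished boundary of the Lagrangian in a fiber. Each subcritical handle is traded for a \emph{coupled Lefschetz handle}, which contains an additional canceling pair. In dimension four, a $1$-handle becomes two $1$-handles and a $2$-handle attached along a vanishing cycle.

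We apply a similar trade to the $1$-handles of a fiber $\Sigma$ of large genus. Choose an arc in the base that passes the critical values in order. Making the trade at a point of the arc allows the later vanishing cycles to use a new band in place of an old one. Thus a spine of $\Sigma$ can be redrawn, one edge at a time, as we travel along the arc. Two further ideas turn this into a genus bound.
\begin{enumerate}
\item The spine need only be \emph{immersed} in a fixed closed surface $S$, with over- and undercrossings. Parts at the top or the bottom of this diagram can be redrawn, and a vanishing cycle can be placed on $S$ whenever it lies at the top.
\item If $S$ is a union of two four-holed spheres, then an arbitrarily long spine can be stored in one of them and circulated through the other. Its pieces leave from the top of the pile and return to the bottom. While they are in transit we can change the marking of $\Sigma$ by generators of its mapping class group.
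\end{enumerate}
Every new Dehn twist comes from a positive stabilization, which is why the filling is preserved.

We do not show that three is the least possible constant. Remark~\ref{rem:genus} explains how the proof uses it.

\begin{question}
Does Theorem~\ref{thm:main} hold with a fiber of genus two?
\end{question}

\subsection{Applications}\label{subsec:applications}

Theorem~\ref{thm:main} applies in particular to the trace of Legendrian surgery on any link in $(S^3,\xi_{\mathrm{st}})$. It also has a consequence for closed manifolds.

\begin{corollary}\label{cor:closed}
Every compact Stein surface embeds smoothly in the total space of a genus three Lefschetz fibration over $S^2$ (not necessarily relatively minimal). The image is the preimage of a disk, with neighborhoods of finitely many disjoint sections over that disk removed.
\end{corollary}

The proof of Theorem~\ref{thm:main} preserves the co-cores of the original critical handles. This allows us to add a genus bound to the main theorem of \cite{BRW} for disks and spheres in dimension four. Regularity is meant in the sense of Eliashberg, Ganatra and Lazarev \cite{EGL}.

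\begin{theorem}\label{thm:lagrangian}
Let $N$ be a regular Lagrangian disk or sphere in a $4$-dimensional Weinstein domain $W$. After a deformation of the pair $(W,N)$, there is a Lefschetz fibration $W\to\D^2$ of genus three in which $N$ is a thimble or a matching cycle, respectively.
\end{theorem}

\subsection{Organization}

Section~\ref{sec:prelim} fixes conventions and states the results that we quote. Section~\ref{sec:diagrams} sets up a calculus of Lefschetz fibrations whose vanishing cycles lie partly on an immersed surface. Section~\ref{sec:proof} runs this calculus in genus three and proves Theorem~\ref{thm:main}. The applications are proved in Section~\ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}

The material in this section is standard. Surfaces are oriented, curves are simple and closed, and $\tau_c$ is the right-handed Dehn twist along $c$, so that a twisted arc turns right when it reaches $c$. In local pictures we use compass directions, with east, north, west, south in counterclockwise order.

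\subsection{Words and Lefschetz moves}

\begin{definition}
A \emph{word} $(F;c_1,\dots,c_m)$ consists of a compact connected surface $F$ with nonempty boundary and a list of isotopy classes of curves on $F$, called its \emph{letters}. It is \emph{allowable} if each letter is nonzero in $H_1(F;\Z)$. Two words are \emph{equivalent}, written $\sim$, if they are related by the following moves and their inverses.
\begin{enumerate}
\item Apply an orientation-preserving diffeomorphism to $F$ and all the letters.
\item Permute the letters cyclically.
\item (Hurwitz move.) Replace adjacent letters $(a,b)$ by $(b,\tau_b(a))$.
\item (Stabilization.) Attach a band to $F$, and add a letter that runs over it exactly once.
\end{enumerate}
\end{definition}

Attaching a band to $F$ is injective on $H_1$, and a curve that runs once over a band is homologically nontrivial. Hence any word equivalent to an allowable word is allowable.

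\begin{theorem}[\cite{LP,AO,Pl,GP}]\label{thm:quoted}
An allowable word determines a Weinstein domain, up to deformation equivalence, with a Lefschetz fibration over $\D^2$ having fiber $F$, vanishing cycles $c_1,\dots,c_m$ and monodromy $\tau_{c_m}\circ\dots\circ\tau_{c_1}$. Every $4$-dimensional Weinstein domain arises in this way. Equivalent allowable words determine deformation equivalent domains.
\end{theorem}

For the last assertion see \cite[\S1.2]{GP}. If $w$ is a block of consecutive letters and $s$ is a letter next to it, then repeated Hurwitz moves give
\begin{equation}\label{eq:hurwitz}
(w,s)\sim(s,\tau_s w),\qquad (s,w)\sim(\tau_s^{-1}w,s).
\end{equation}
We call a band \emph{private} to a letter if that letter runs over it once and all other letters avoid it. By (2) and (4), a letter and a private band for it can be inserted or deleted together, at any position in the word.

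All of our computations with Dehn twists reduce to one local picture.

\begin{lemma}\label{lem:turn}
Let $s$ be a curve, and let $a$ and $b$ be arcs which meet $s$ only at a point $p$. Suppose that the tangent lines of $a,s,b$ at $p$ are distinct and in counterclockwise order. Then $\tau_s(a)$ can be drawn so that it agrees with $a$ outside a thin neighborhood of $s$ and misses $b$ inside that neighborhood. The same holds for a bundle of parallel copies of $a$. If the order is clockwise, the conclusion holds for $\tau_s^{-1}(a)$.
\end{lemma}

\begin{proof}
Let $a$ run from south to north, $s$ from southeast to northwest, and $b$ from east to west. The twisted arc arrives from the south and leaves to the southeast before reaching $b$. It follows $s$, returns from the northwest, and leaves to the north, again before reaching $b$. The clockwise case is the mirror image.
\end{proof}

\subsection{Chains}\label{subsec:chains}

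Let $g\geq2$ and $n=2g+1$. The \emph{chain graph} $C_n$ has vertices $v_1,\dots,v_n$, with two edges $e_i^+,e_i^-$ joining $v_i$ to $v_{i+1}$. We make it a ribbon graph by giving the edges at $v_i$ the counterclockwise order
\begin{equation}\label{eq:order}
e_{i-1}^+,\quad e_i^-,\quad e_{i-1}^-,\quad e_i^+,
\end{equation}
omitting those that do not exist when $i=1$ or $i=n$. Consecutive cycles $\ell_i=e_i^+\cup e_i^-$ cross once. The ribbon surface $\Sigma$ of $C_n$ is therefore a neighborhood of a chain of $2g$ curves, and it has genus $g$ and one boundary component.

A neighborhood of $\ell_1\cup\ell_2\cup\ell_3$ has two boundary curves $d_+,d_-$. We label them so that $d_\pm$ meets $C_n$ in a single point, which lies on $e_4^\pm$.

\begin{lemma}\label{lem:monoid}
The elements $\tau_{\ell_1}^{\pm1},\dots,\tau_{\ell_{2g}}^{\pm1},\tau_{d_+},\tau_{d_-}$ generate the mapping class group $\Mod(\Sigma)$ as a monoid.
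\end{lemma}

\begin{proof}
They include the Humphries generators, so they generate it as a group \cite{Hu}, \cite[\S4.4]{FM}. The twists $\tau_{d_\pm}$ commute, and the chain relation $\tau_{d_+}\tau_{d_-}=(\tau_{\ell_1}\tau_{\ell_2}\tau_{\ell_3})^4$ of \cite[\S4.4]{FM} shows that their inverses lie in the monoid.
\end{proof}

\section{Lefschetz handles on immersed fibers}\label{sec:diagrams}

Throughout this section $S$ is a closed connected surface of any genus.

\subsection{Diagrams and stages}

\begin{definition}
A \emph{diagram} is a finite graph $\Gamma$ drawn piecewise smoothly on $S$, embedded except for finitely many transverse double points in the interiors of edges. At each of these \emph{crossings}, one strand is designated the overstrand and the other the understrand. The orientation of $S$ gives a cyclic order to the edges at each vertex, and $\Sigma(\Gamma)$ denotes the resulting abstract ribbon surface.

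A subgraph is \emph{upper} if it contains no understrand, and \emph{lower} if it contains no overstrand.
\end{definition}

We freely subdivide edges at points other than crossings. Upper and lower subgraphs are embedded in $S$.

The next definition records a partly finished construction. The list $u$ consists of the vanishing cycles already placed on $S$, and $w$ consists of those still to be placed.

\begin{definition}\label{def:stage}
Let $\Gamma$ be a diagram and $w$ a list of curves on $\Sigma(\Gamma)$. A \emph{stage} over $(\Gamma,w)$ consists of the following data.
\begin{enumerate}
\item A surface $F$, obtained from $S$ by removing the interiors of finitely many disjoint closed disks, the \emph{holes}. The holes miss $\Gamma$, and each component of $S\setminus\Gamma$ contains at least one.
\item For each crossing $x$, a properly embedded arc $\delta_x\subset F$ that meets $\Gamma$ only at $x$. The tangent lines of the overstrand, $\delta_x$ and the understrand are in counterclockwise order. These arcs are pairwise disjoint, and no hole meets more than one of their endpoints.
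\item A list $u$ of curves on $F$.
\end{enumerate}
\end{definition}

A stage determines a word as follows. Attach a band $h_x$ to $F$ at the two ends of each $\delta_x$, and call the result $\widehat F$. Let $s_x$ be the union of $\delta_x$ and the core of $h_x$. These curves are disjoint, and we write $\bs$ for the list of them in any order. At each crossing, apply $\tau_{s_x}$ to the overstrand only. By Lemma~\ref{lem:turn}, the overstrand now passes over $h_x$ and misses the understrand. This embeds the abstract graph $\Gamma$ in $\widehat F$, and hence embeds $\Sigma(\Gamma)$. The \emph{resolved word} of the stage is
\[
(\widehat F;\ u,\ \bs,\ w).
\]
Removing crossings by stabilizations is familiar from the algorithms that put a Legendrian link on a page \cite{AO,Av}. Here the bands $h_x$ will all be temporary.

We write
\[
(\Gamma,w)\go(\Gamma',w')
\]
if for every stage over $(\Gamma,w)$ there is a stage over $(\Gamma',w')$ with an equivalent resolved word. This relation is transitive. Since it refers to every stage, we will never need to know what the curves of $u$ look like.

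\begin{lemma}\label{lem:basic}
Let $w$ be a list of curves on $\Sigma(\Gamma)$.
\begin{enumerate}
\item \emph{(Erasing.)} Suppose that $w$ lies on $\Sigma(\Gamma')$ for a subgraph $\Gamma'$. A stage over $(\Gamma,w)$ restricts to a stage over $(\Gamma',w)$, and their resolved words are equivalent.
\item \emph{(Placing a letter.)} Suppose that $w=(c,w')$ with $c$ on the ribbon of an upper subgraph, or that $w=(w',c)$ with $c$ on the ribbon of a lower subgraph. Then $(\Gamma,w)\go(\Gamma,w')$.
\item \emph{(Twisting.)} If $c$ is a simple cycle of $\Gamma$ that passes through no crossing, then $(\Gamma,w)\go(\Gamma,\tau_c^{\pm1}w)$ for either sign.
\item If $\Gamma'$ is obtained from $\Gamma$ by an isotopy of $S$, or by contracting an edge with distinct endpoints and no crossings, then $(\Gamma,w)\go(\Gamma',w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider in turn each crossing $x$ of $\Gamma$ that is not a crossing of $\Gamma'$. If its overstrand is not in $\Gamma'$, then $h_x$ is private to $s_x$ and we destabilize. Otherwise only the overstrand is in $\Gamma'$. Then $w=\tau_{s_x}\overline w$ on $\widehat F$, where $\overline w$ goes straight through $x$ and avoids $h_x$. Put $s_x$ last in $\bs$. By \eqref{eq:hurwitz} we have $(s_x,w)\sim(\overline w,s_x)$, and again we can destabilize.

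(2) In both cases the subgraph is embedded, so $c$ projects to a simple curve $\overline c\subset F$. In the upper case $\overline c$ meets the arcs $\delta_x$ only along overstrands, so $c=\bigl(\prod_x\tau_{s_x}\bigr)(\overline c)$ on $\widehat F$. Hence
\[
(u,\bs,c,w')\sim(u,\overline c,\bs,w').
\]
In the lower case $c=\overline c$, and a cyclic permutation gives $(u,\bs,w',c)\sim(\overline c,u,\bs,w')$. In either case we add $\overline c$ to $u$.

(3) A thin annulus about $c$ lies in both $F$ and $\Sigma(\Gamma)\subset\widehat F$, and it misses $\bs$. Applying the diffeomorphism $\tau_c^{\pm1}$ to the resolved word gives $(\widehat F;\tau_c^{\pm1}u,\bs,\tau_c^{\pm1}w)$.

(4) An isotopy of $S$ carries stages to stages. A contraction can be performed in a thin neighborhood of the edge, where it does not change the subsurface $\Sigma(\Gamma)\subset\widehat F$ up to isotopy.
\end{proof}

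The next lemma provides the first stage. Call a diagram \emph{ascending} if it can be drawn, starting from a point, as a sequence of embedded arcs, each of which begins on the part already drawn and passes over every earlier strand that it crosses.

\begin{lemma}\label{lem:start}
If $\Gamma$ is ascending, then for every $w$ there is a stage over $(\Gamma,w)$ whose resolved word is equivalent to $(\Sigma(\Gamma);w)$.
\end{lemma}

\begin{proof}
Let $G\subset S$ be the image of $\Gamma$, with the crossings regarded as vertices, and let $F_0$ be a regular neighborhood of $G$. Take each $\delta_x$ to be the appropriate short diagonal of $F_0$ at $x$, and form $\widehat F_0$ as above.

Number the crossings $x_1,\dots,x_k$ in the order in which they appear during the drawing. Let $a_j$ and $b_j$ be short segments of the overstrand just before and just after $x_j$. Then $\widehat F_0$ is the ribbon surface of the graph obtained from $G$ by adding, for each $j$, an edge $h_j$ from the beginning of $a_j$ to the end of $b_j$. In this graph $s_{x_j}=a_j\cup b_j\cup h_j$, and $\Gamma$ is the complement of the open edges $a_j,b_j$.

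The part of $G$ drawn before $a_j$ is connected. It contains both ends of $a_j$, since $x_j$ lies on an earlier strand. Close $a_j$ up to a cycle $z_j\subset G$ by a simple path in this part. Then $z_j$ avoids $b_j$, and it avoids $a_i$ and $b_i$ for $i>j$. In the word
\[
(\widehat F_0;\ z_1,\dots,z_k,\ \bs,\ w),
\]
the band $b_k$ is private to $s_{x_k}$. After we delete both, $a_k$ is private to $z_k$. Continuing downward in $j$, we destabilize this word to $(\Sigma(\Gamma);w)$.

It remains to enlarge $F_0$. In the closure of $S\setminus F_0$ choose disjoint small disks: one meeting $\partial F_0$ in an interval about each endpoint of each $\delta_x$, and one in the interior of each component. Let $F$ be the surface with these holes. Up to isotopy, $F$ is obtained from $F_0$ by attaching bands away from the endpoints of the $\delta_x$. Make each attachment a stabilization, with its new letter contained in $F$. Let $u$ consist of these letters and the $z_j$.
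\end{proof}

\subsection{Exchanging edges}

We now add an edge to a diagram together with a canceling vanishing cycle.

\begin{lemma}\label{lem:exchange}
Let $\Gamma^+=\Gamma\cup e$, where $e$ is an embedded arc with both ends on $\Gamma$, away from the crossings. Let $s\subset\Sigma(\Gamma^+)$ be a curve that runs once over $e$.
\begin{enumerate}
\item If $s$ lies on the ribbon of an upper subgraph of $\Gamma^+$, then $(\Gamma,w)\go(\Gamma^+,\tau_sw)$.
\item If $s$ lies on the ribbon of a lower subgraph of $\Gamma^+$, then $(\Gamma,w)\go(\Gamma^+,\tau_s^{-1}w)$.
\end{enumerate}
Suppose in addition that, within $\Sigma(\Gamma^+)$, the curve $s$ meets $\Gamma$ at only one point $p$, in the interior of an edge $f$ along which $s$ runs once. Suppose that $s$ passes there from the right side of $f$ to the left in case \emph{(1)}, and from left to right in case \emph{(2)}. Then the twisted list can be isotoped off the band of $f$, so $f$ can be erased.
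\end{lemma}

Here right and left refer to the direction of travel along $s$. The condition is the same for both directions.

\begin{proof}
Take a stage over $(\Gamma,w)$. We first rearrange the holes. An isotopy of $S$ that fixes $\Gamma$, and carries the other data along, does not affect the resolved word. Use one to shrink each half of each $\delta_x$, with the hole at its end, toward $x$, and to shrink the other holes. All holes and arcs $\delta_x$ can then be assumed to miss $e$.

We can split a small hole off any hole by attaching a short band. This is a stabilization if we add to $u$ a curve encircling the small hole. The small hole can then be moved anywhere in its component of $S\setminus\Gamma$, away from the other holes and the arcs $\delta_x$. In this way we create a hole in each component of $S\setminus\Gamma^+$, two holes next to each new crossing to serve as the ends of a short arc $\delta_x$, and one more hole $H$ that cuts across $e$.

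Let $\Gamma^\circ$ be $\Gamma^+$ with a short open segment containing $e\cap H$ removed. We now have a stage over $(\Gamma^\circ,w)$. By Lemma~\ref{lem:basic}(1), its resolved word $(u,\bs,w)$ is equivalent to the original one.

Attach a band across $H$, along $e$. No letter of $(u,\bs,w)$ meets this band, and $s$ runs over it once. We may therefore insert $s$ as a stabilization, either just after or just before $w$. By \eqref{eq:hurwitz},
\[
(\Gamma,w)\go\bigl(\Gamma^+,(s,\tau_sw)\bigr)
\qquad\text{and}\qquad
(\Gamma,w)\go\bigl(\Gamma^+,(\tau_s^{-1}w,s)\bigr).
\]
Lemma~\ref{lem:basic}(2) gives (1) and (2).

For the last assertion, draw $w$ so close to $\Gamma$ that it meets $s$ only in parallel strands near $p$. Apply Lemma~\ref{lem:turn} with $a=f$ and with $b$ the co-core of the band of $f$ through $p$.
\end{proof}

\begin{remark}
In the last part of Lemma~\ref{lem:exchange}, the $1$-handle $f$ has been traded for the $1$-handles $f,e$ and a $2$-handle along $s$. This is the pattern $h_1\cup h_1\cup h_2$ of the coupled Lefschetz $1$-handle in \cite[\S3]{BRW}. The edge $f$ leaves the diagram but stays in $F$, where the curves of $u$ may use it.
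\end{remark}

A \emph{star} is a union of $k\geq2$ arcs, its \emph{legs}, which run from a common center to distinct \emph{leaves} and are otherwise disjoint. A star \emph{in $\Gamma$} is required to contain every edge-end at its center and no other branching, and to have its leaves in the interiors of edges, away from crossings. At each leaf, the rest of that edge is called the \emph{continuation}.

\begin{lemma}[Moving a star]\label{lem:star}
Let $X$ be a star in $\Gamma$. Let $X'\subset S$ be an embedded star in general position, with the same leaves and the same cyclic order of legs, which meets $X$ only at the leaves. Let $\Gamma'$ be obtained by replacing $X$ with $X'$. Assume one of the following.
\begin{enumerate}
\item $X$ is upper, $X'$ is drawn over everything that it crosses, and at each leaf the leg of $X$, the leg of $X'$ and the continuation are in clockwise order.
\item $X$ is lower, $X'$ is drawn under everything that it crosses, and at each leaf this order is counterclockwise.
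\end{enumerate}
Then $(\Gamma,w)\go(\Gamma',w)$, under the natural identification $\Sigma(\Gamma)=\Sigma(\Gamma')$.
\end{lemma}

\begin{proof}
We prove (1); the proof of (2) is its mirror image. Let $v$ and $v'$ be the centers. Number the legs $f_1,\dots,f_k$ of $X$ and $f'_1,\dots,f'_k$ of $X'$ clockwise, with $f_j$ and $f'_j$ ending at the leaf $q_j$. For $j=1,\dots,k-1$ we apply Lemma~\ref{lem:exchange}(1) to
\[
s_j=f'_j\cup f_j\cup f_{j+1}\cup f'_{j+1}
\]
and erase $f_j$. The new edge is $f_1'\cup f_2'$ when $j=1$, and $f'_{j+1}$ afterward. The cycle $s_j$ is upper, because $X$ and $X'$ do not cross.

To check the side condition, travel along $s_j$ through $v',q_j,v,q_{j+1}$. The path turns through an empty corner on its right at $v'$, since $f'_{j+1}$ follows $f'_j$ clockwise. It does so again at $q_j$, since $f_j'$ follows $f_j$ clockwise. It turns through an empty corner on its left at $v$, since $f_{j+1}$ follows $f_j$ clockwise, and again at $q_{j+1}$, since $f'_{j+1}$ follows $f_{j+1}$. We can therefore push $s_j$ to the right before the middle of $f_j$ and to the left after it, changing back along the new edge. It then meets the current graph only once, on $f_j$, passing from right to left.

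After these steps $f_k$ is a dangling edge, and we erase it as well. All twists and isotopies took place in the ribbon of $X\cup X'$. Outside that ribbon the final list agrees with $w$. Inside, it lies on the ribbon of $X'$, which is a disk, so its arcs are determined by their endpoints. Thus the final list is $w$.
\end{proof}

\begin{lemma}[Sliding an edge]\label{lem:slide}
Let $\Gamma_0\subset\Gamma$ be a connected upper subgraph containing a cycle. Let $d\subset\Sigma(\Gamma)$ be a boundary curve of a thin neighborhood of $\Gamma_0$, and suppose that $d$ meets $\Gamma$ in exactly one point. Then $(\Gamma,w)\go(\Gamma,\tau_dw)$.
\end{lemma}

\begin{proof}
Let $f$ be the edge that meets $d$. Draw it leaving $\Gamma_0$ northward at a point $v$, with the two neighboring edges, which belong to $\Gamma_0$, running west and east. Choose $q\in f$ close to $v$. Join $q$ to a nearby point of the western edge by a short arc $e$, cutting off a small triangle with no crossings on it.

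Define $s\subset\Sigma(\Gamma\cup e)$ as follows. Start at the foot of $e$, follow $d$ westward, and continue until it returns from the east. Then run north along the east side of $f$, cross to the west side between $v$ and $q$, and return along $e$. This curve lies on the ribbon of the upper subgraph $\Gamma_0\cup[v,q]\cup e$. It meets $\Gamma$ once, passing from right to left. By Lemma~\ref{lem:exchange}, we have $(\Gamma,w)\go(\Gamma',\tau_sw)$, where $\Gamma'$ is $\Gamma\cup e$ with the segment from $v$ to $q$ erased.

Contracting the short edge between $v$ and the foot of $e$ turns $\Gamma'$ into a diagram isotopic to $\Gamma$. The resulting identification of ribbons can be seen by filling in the triangle: this makes $\Sigma(\Gamma\cup e)$ into a surface that differs from each of $\Sigma(\Gamma)$ and $\Sigma(\Gamma')$ by a collar. In that surface $s$ is isotopic to $d$. So $\tau_sw$ is identified with $\tau_dw$, and Lemma~\ref{lem:basic}(4) finishes the proof.
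\end{proof}

\section{Proof of main theorem}\label{sec:proof}

By Theorem~\ref{thm:quoted}, it is enough to prove the following.

\begin{theorem}\label{thm:main_alt}
Every allowable word is equivalent to a word on a surface of genus three.
\end{theorem}

From now on $S$ has genus three. Write $S=R\cup L$, where $R$ and $L$ are four-holed spheres, oriented as subsurfaces of $S$, with common boundary circles $A_+,A_-,B_+,B_-$. Fix $n=2g+1\geq5$. We first describe a family of drawings of the chain graph $C_n$ in either half.

Let $P$ be $R$ or $L$. A \emph{gate of index $i$} in $P$ is a pair $K_i=\kappa_i^+\cup\kappa_i^-$ of disjoint properly embedded oriented arcs, where $\kappa_i^\sigma$ runs from $A_\sigma$ to $B_{(-1)^i\sigma}$.

Suppose that $K_{i-1}$ and $K_i$ are disjoint gates. If each boundary circle of $P$ is collapsed to a point, then the arcs
\begin{equation}\label{eq:octagon}
\kappa_{i-1}^+,\quad \kappa_i^-\text{ reversed},\quad \kappa_{i-1}^-,\quad \kappa_i^+\text{ reversed}
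\end{equation}
form an oriented simple closed curve on a sphere. So the two gates cut $P$ into two octagons. Let $O_i$ be the one on the left of this curve. It lies on the left of both arcs of $K_{i-1}$ and on the right of both arcs of $K_i$.

\begin{definition}\label{def:ladder}
A \emph{ladder} in $P$ is a sequence $\X=(K_0,X_1,K_1,\dots,X_n,K_n)$ with the following properties, and otherwise in general position.
\begin{enumerate}
\item $K_i$ is a gate of index $i$, and consecutive gates are disjoint.
\item $X_i\subset O_i$ is an embedded star with four legs that meets $\partial O_i$ only in its leaves. Its two \emph{incoming} legs end at the terminal points of $K_{i-1}$. Its two \emph{outgoing} legs end at the initial points of $K_i$.
\item For $1\leq i<n$, the outgoing legs of $X_i$ miss $K_{i+1}$, and the incoming legs of $X_{i+1}$ miss $K_{i-1}$.
\end{enumerate}
The diagram $\Gamma(\X)$ is the union of $X_1,K_1,\dots,K_{n-1},X_n$, without the incoming legs of $X_1$ and the outgoing legs of $X_n$. At each crossing, the earlier term of the sequence passes over the later one.
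\end{definition}

The underlying graph of $\Gamma(\X)$ is $C_n$. The vertex $v_i$ is the center of $X_i$, and the edge $e_i^\sigma$ consists of an outgoing leg of $X_i$, the arc $\kappa_i^\sigma$, and an incoming leg of $X_{i+1}$. By \eqref{eq:octagon} the cyclic order at $v_i$ is \eqref{eq:order}, so $\Sigma(\Gamma(\X))=\Sigma$. Drawing the terms in reverse order shows that $\Gamma(\X)$ is ascending.

The outgoing legs of $X_i$ reach $K_i$ from the right and miss $K_{i+1}$, so their interiors lie outside $O_{i+1}$. In the same way, the interiors of the incoming legs of $X_{i+1}$ lie outside $O_i$. Therefore
\begin{equation}\label{eq:uncrossed}
\text{no crossing among $K_{i-1},X_i,K_i,X_{i+1},K_{i+1}$ lies on the cycle $\ell_i$.}
\end{equation}

\begin{lemma}\label{lem:ladder}
There is a ladder in $P$ whose gates have any prescribed distinct initial points on the appropriate circles. The same holds if the terminal points are prescribed instead.
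\end{lemma}

\begin{proof}
Cutting $P$ along a gate $K_i$ gives an annulus. Each of its boundary circles is made of the two sides of one arc $\kappa_i^\sigma$, together with the two intervals obtained by cutting open $A_\sigma$ and $B_{(-1)^i\sigma}$. The arcs of a disjoint gate of index $i\pm1$ are spanning arcs of this annulus.

Choose $K_0$ with the prescribed ends. An annulus contains two disjoint spanning arcs with any given distinct endpoints, so we can choose $K_1$, and then $X_1\subset O_1$.

Suppose that the sequence has been constructed as far as $K_i$, with $i\geq1$, and cut along $K_i$. The outgoing legs of $X_i$ form a spanning arc $\beta\subset O_i$. Choose an arc $\beta'$ across the octagon complementary to $O_i$, joining the two terminal points of $K_i$. The spanning arcs $\beta,\beta'$ are disjoint and miss $K_{i-1}$. They cut the annulus into two disks, and on each boundary circle their endpoints separate the $A$-interval from the $B$-interval. One of the disks contains $\kappa_{i-1}^+$, so it meets the intervals of $A_+$ and $B_{(-1)^{i-1}}$. The other meets the remaining two intervals and contains $\kappa_{i-1}^-$.

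The arc $\kappa_{i+1}^\sigma$ must join the same two circles as $\kappa_{i-1}^\sigma$. Draw it, with its prescribed endpoint, in the disk containing $\kappa_{i-1}^\sigma$; the two arcs are allowed to cross. Then $K_{i+1}$ is a gate that misses $K_i$, $\beta$ and $\beta'$. Since $\beta'$ starts on the left of $K_i$, it lies in $O_{i+1}$, where it separates the two sides belonging to $K_{i+1}$. Join the midpoint of $\beta'$ to the initial points of $K_{i+1}$ inside $O_{i+1}$ to obtain $X_{i+1}$. Condition (3) holds by construction. A small perturbation gives general position.
\end{proof}

The next proposition describes one circuit of the spine through $L$ and back to $R$.

\begin{proposition}\label{prop:circuit}
For every ladder $\X$ in $R$ there is a ladder $\X''$ in $R$ with the following properties, for every list $w$ of curves on $\Sigma$.
\begin{enumerate}
\item If $\phi$ is one of $\tau_{\ell_i}^{\pm1},\tau_{d_+},\tau_{d_-}$, then $(\Gamma(\X),w)\go(\Gamma(\X''),\phi w)$.
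\item $\bigl(\Gamma(\X),(\ell_1,w)\bigr)\go(\Gamma(\X''),w)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:ladder}, choose a ladder $\X'$ in $L$ whose gates have the same initial points as those of $\X$. Then choose a ladder $\X''$ in $R$ whose gates have the same terminal points as those of $\X'$. Apart from these coincidences, put the three ladders in general position. We use primes to distinguish their terms. Set
\[
U_i=K_{i-1}\cup X_i,\quad U_i'=K'_{i-1}\cup X'_i,\quad V_i'=X_i'\cup K_i',\quad V_i''=X_i''\cup K_i'',
\]
leaving out, for $i=1$ and $i=n$, the parts that do not belong to the diagrams. Each of these is an embedded star. The stars $U_i$ and $U_i'$ have the same leaves, on $A_\pm$, and the stars $V_i'$ and $V_i''$ have the same leaves, on $B_\pm$. The two stars of each pair lie in opposite halves of $S$ and meet only at their leaves. All have the cyclic order \eqref{eq:order}.

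\medskip
\noindent\textsc{Step 1:} \emph{The circuit.}
\medskip

Let $T_i$ be the operation of replacing $U_i$ with $U_i'$, drawn over everything. Let $Z_i$ be the operation of replacing $V_i'$ with $V_i''$, drawn under everything. Starting from $\Gamma(\X)$, perform
\[
T_1,\ T_2,\ Z_1,\ T_3,\ Z_2,\ \dots,\ T_n,\ Z_{n-1},\ Z_n.
\]
The final diagram is $\Gamma(\X'')$, since each $V_i''$ is drawn under the earlier ones. We claim that Lemma~\ref{lem:star} applies to every operation.

First consider the crossings. Just before $T_i$, the part of the diagram in $R$ consists of $U_i,\dots,U_n$, in descending order, and some stars $V_j''$ lying under all of them. So $U_i$ is upper. Just before $Z_i$, for $i<n$, the part in $L$ is
\begin{equation}\label{eq:transit}
X_i'\cup K_i'\cup X_{i+1}'.
\end{equation}
Its only crossings are between $X_i'$ and $X_{i+1}'$, and the latter was drawn later and on top. So $V_i'$ is lower. Just before $Z_n$, the star $V_n'$ is alone in $L$.

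Next consider the order at the leaves. At a point of $\partial R$, take coordinates in which $R$ lies to the north and $L$ to the south. Recall that outgoing legs reach a gate from its right, and incoming legs leave it on its left.

At the common initial point of $\kappa_i^\sigma$ and $(\kappa_i^\sigma)'$, the four relevant arcs point in these directions:
\[
K_i:\ \text{N},\qquad X_i:\ \text{NE},\qquad K_i':\ \text{S},\qquad X_i':\ \text{SW}.
\]
For $T_i$, the old leg, new leg and continuation belong to $X_i,X_i',K_i$. For $T_{i+1}$, they belong to $K_i,K_i',X_i'$. Both triples are in clockwise order.

At the common terminal point of $(\kappa_i^\sigma)'$ and $(\kappa_i^\sigma)''$, the directions are
\[
K_i'':\ \text{N},\qquad X_{i+1}'':\ \text{NE},\qquad K_i':\ \text{S},\qquad X_{i+1}':\ \text{SW}.
\]
For $Z_i$, the old leg, new leg and continuation belong to $K_i',K_i'',X_{i+1}'$. For $Z_{i+1}$, they belong to $X_{i+1}',X_{i+1}'',K_i''$. Both triples are in counterclockwise order.

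This proves the claim. Every intermediate diagram has ribbon surface $\Sigma$, and each operation carries any list on $\Sigma$ along unchanged. We obtain (1) and (2) by interrupting the circuit once.

\medskip
\noindent\textsc{Step 2:} \emph{The curves $\ell_i$.}
\medskip

Stop just before $Z_i$, where $1\leq i<n$. The cycle $\ell_i$ lies in \eqref{eq:transit}, and by \eqref{eq:uncrossed} it passes through no crossing. Lemma~\ref{lem:basic}(3) allows us to apply $\tau_{\ell_i}^{\pm1}$ to the list. The cycle is also upper, so for $i=1$ Lemma~\ref{lem:basic}(2) allows us to remove an initial letter $\ell_1$.

\medskip
\noindent\textsc{Step 3:} \emph{The curves $d_\pm$.}
\medskip

Stop just before $Z_1$, and let $\Gamma_0=\ell_1\cup\ell_2\cup\ell_3$. Its part in $L$ consists of $\ell_1$ and the outgoing legs of $X_2'$. This is everything in $L$, and it has no crossings by \eqref{eq:uncrossed}. Its part in $R$ consists of $K_2,X_3,K_3$ and the incoming legs of $X_4$. These do not cross one another, by Definition~\ref{def:ladder} and \eqref{eq:uncrossed}, and they pass over every other strand that they cross. Thus $\Gamma_0$ is upper. Each of $d_\pm$ meets $C_n$ once, so Lemma~\ref{lem:slide} allows us to apply $\tau_{d_+}$ or $\tau_{d_-}$ to the list.
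\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main_alt}]
Stabilize the given word until its surface has connected boundary and genus $g\geq2$. It then has the form $(\Sigma;w)$, with $\Sigma$ as in Section~\ref{subsec:chains}. Since $\partial\Sigma$ is connected and the word is allowable, every letter is nonseparating. Choose a ladder $\X$ in $R$. By Lemma~\ref{lem:start}, there is a stage over $(\Gamma(\X),w)$ whose resolved word is equivalent to $(\Sigma;w)$.

Suppose that $w=(c,w')$. The group $\Mod(\Sigma)$ acts transitively on nonseparating curves, so $\phi(c)=\ell_1$ for some $\phi$. By Lemma~\ref{lem:monoid} and repeated use of Proposition~\ref{prop:circuit}, there are ladders $\X_1,\X_2$ in $R$ with
\[
\bigl(\Gamma(\X),(c,w')\bigr)\go\bigl(\Gamma(\X_1),(\ell_1,\phi w')\bigr)\go\bigl(\Gamma(\X_2),\phi w'\bigr).
\]
The list $\phi w'$ is shorter than $w$, and it still consists of nonseparating curves. By induction we reach a stage in which the list is empty. Its resolved word is $(\widehat F;u,\bs)$, and each band $h_x$ is private to $s_x$. Destabilizing all of them leaves $(F;u)$, where $F$ is the complement of finitely many disks in $S$.
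\end{proof}

\begin{remark}\label{rem:genus}
The orientations of $\partial R$ and $\partial L$ are opposite, so points on one circle appear in opposite cyclic orders from the two sides. With four circles, each star that we move has at most two leaves on any one of them, and this reversal imposes no condition. The graph $C_n$ also immerses in a pair of pants, by an immersion that identifies $B_+$ with $B_-$. That circle then carries four leaves of a star, and the construction above does not carry over to genus two.
\end{remark}

\section{Embeddings and Lagrangians over arcs}\label{sec:applications}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
We apply the compactification of Akbulut and \"Ozba\u{g}c\i{} \cite{AO2} to a genus three word $(F;u)$ for the Stein surface. Filling in the holes of each fiber gives a Lefschetz fibration over $\D^2$ with fiber $S$, in which the holes sweep out neighborhoods of disjoint sections. Every mapping class of the closed surface $S$ is a product of right-handed Dehn twists. We can therefore add critical points until the monodromy is trivial, and then extend the fibration over $S^2$.
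\end{proof}

Call a letter \emph{passive} in a sequence of moves if it is never deleted, and if no Hurwitz move twists another letter along it.

\begin{lemma}\label{lem:passive}
In Theorem~\ref{thm:main_alt}, the moves can be chosen so that every letter of the original word is passive.
\end{lemma}

\begin{proof}
Hurwitz moves occur only in Lemmas~\ref{lem:basic} and~\ref{lem:exchange}. There the twisting curve is either some $s_x$ or the newly inserted curve $s$. The twist in Lemma~\ref{lem:basic}(3) is a diffeomorphism of the whole word. Lemma~\ref{lem:start} is used only to stabilize the original word, and after that the only letters deleted are the $s_x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lagrangian}]
We use two cases of the main theorem of \cite{BRW}. After a Weinstein homotopy, a regular Lagrangian disk is the thimble over an arc from a critical value to $\partial\D^2$ in some Lefschetz fibration, and a regular Lagrangian sphere is a matching cycle.

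\medskip
\noindent\textsc{Case 1:} \emph{$N$ is a disk.}
\medskip

Choose vanishing paths that avoid the interior of the arc. Then $N$ is the co-core of the handle attached along one letter $c$. Let $W_0$ be the total space of the word with $c$ omitted. The pair $(W,N)$ is determined by $W_0$ and the Legendrian knot $\Lambda\subset\partial W_0$ obtained by realizing $c$ on the page given by its position in the word.

Apply Lemma~\ref{lem:passive}, and omit $c$ from every word in the sequence. Since $c$ is passive, the remaining moves define a deformation of $W_0$. A Hurwitz move that replaces $c$ by $\tau_s^{\pm1}(c)$ is a Legendrian isotopy of $\Lambda$ to a page on the other side of the critical value of $s$. The other moves relabel the data, slide handles attached on other pages, or add or cancel a pair of handles disjoint from $\Lambda$. So the pair $(W_0,\Lambda)$ is preserved up to deformation. Hence $N$ is the co-core for the corresponding letter of the genus three word, and this co-core is a thimble.

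\medskip
\noindent\textsc{Case 2:} \emph{$N$ is a sphere.}
\medskip

Choose vanishing paths so that the matching path gives two equal adjacent letters $(c,c)$. Omit one of them, and let $W'$ be the resulting domain, with $D\subset W'$ the co-core for the other. Repeating the letter attaches a critical handle along $\partial D$, and $N$ is the union of $D$ with the core of that handle. Apply Case 1 to $(W',D)$, and repeat the letter corresponding to $D$ in the resulting genus three word. This recovers $(W,N)$ with $N$ as a matching cycle.
\end{proof}

\end{document}
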